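\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\ip}[1]{\langle #1\rangle}
\title{\textbf{Classification of isoparametric hypersurfaces in $S^p\times S^q$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the isoparametric hypersurfaces in a product of two round spheres of arbitrary dimensions and radii, with no completeness assumption. Apart from products, they come from the inner product, Clifford modules, Hopf maps, or the multiplication of octonions. In particular, the bi-degrees $(3,3)$, $(4,4)$ and $(6,6)$ occur only on $S^7\times S^7$. This settles the remaining case of the classification in products of two space forms.
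\end{abstract}

\section{Introduction}

A hypersurface of a Riemannian manifold is isoparametric if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. Equivalently, it is locally a regular level set of a function $F$ for which $|\grad F|^2$ and $\Delta F$ depend only on $F$. In a sphere, M\"unzner \cite{Mu} showed that $F$ can be taken to be a polynomial of degree $1,2,3,4$ or $6$. These Cartan--M\"unzner polynomials have been classified through the work of Cartan, Dorfmeister--Neher, Cecil--Chi--Jensen, Chi, Miyaoka and others \cite{CR,DN,CCJ,Chi,Mi2}.

The study of products of two space forms began with Urbano's classification in $S^2\times S^2$ \cite{Ur}. Gao, Ma and Yao \cite{GMY} treated the other products of surfaces. De Lima and Pipoli \cite{dLP1} and Tan, Xie and Yan \cite{TXY} treated products with a Euclidean factor, and de Lima and Pipoli \cite{dLP2} proved that the angle function is always constant. Recently Chen, Liu and Yang \cite{CLY} classified isoparametric submanifolds of all codimensions, with the exception of hypersurfaces in $\mathbb H^p\times\mathbb H^q$ and $S^p\times S^q$. Li, Tan and Yao \cite{LTY} settled the hyperbolic case.

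For spheres, the closest work is that of Wang \cite{Wa}. He showed that a closed isoparametric hypersurface in $S^n\times S^n$, if it is not a product, is a level set of a polynomial of bi-degree $(g,g)$ with $g\in\{1,2,3,4,6\}$, and he studied the cases $g=1,2$. The cases $g=3,4,6$ and factors of different dimensions were left open.

We give the complete classification. Points of $S^p(r_1)\times S^q(r_2)$ are written as pairs $(x,y)$ of unit vectors, and $h:\R^{2m}\to\R^{m+1}$ denotes the Hopf map, $m=2,4,8$.

\begin{theorem}
Let $p\ge q\ge2$ and $r_1,r_2>0$. A connected hypersurface of $S^p(r_1)\times S^q(r_2)$ is isoparametric if and only if, up to the action of $O(p+1)\times O(q+1)$, it is an open subset of a regular level set of one of the following functions:
\begin{itemize}
\item[(A)] $f(x)$ or $f(y)$, where $f$ is a Cartan--M\"unzner polynomial;
\item[(B)] $\ip{x,y}$, where $p=q$;
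\item[(C)] $\sum_{i=0}^{k-1}\ip{x,E_iy}^2$, where $p=q$, $2\le k\le p-1$, $E_0=I$, and $E_1,\dots,E_{k-1}$ are anticommuting orthogonal complex structures;
\item[(D)] $\ip{h(x),y}$, where $(p,q)=(3,2)$, $(7,4)$ or $(15,8)$;
\item[(E)] $\ip{h(x),h(y)}$, where $p=q=15$;
\item[(F)] $f(xy)$, where $p=q=7$, $xy$ is the product of octonions, and $f$ is a Cartan--M\"unzner polynomial of degree $3$, $4$ or $6$ on $\mathbb O$.
\end{itemize}
\end{theorem}

Thus, for $p>q$, there are only three families other than products. For $p=q$ even, including $p=4$, there is only (B). Together with \cite{GMY,dLP1,CLY,LTY}, the Theorem completes the classification of isoparametric submanifolds in products of two simply connected space forms of curvature $-1$, $0$ or $1$.

Example (B) appears in \cite{QT,Ur}, (C) is due to Cui \cite{Cui} and Wang \cite{Wa}, and (F) is in \cite{Wa}. The hypersurfaces (D) are orbits of known cohomogeneity one actions; see \cite{Ko} for $S^{15}\times S^8$. Example (E) has bi-degree $(2,2)$ but is not congruent to any example (C), so it must be added to the list in \cite{Wa}. We therefore prove the case $(2,2)$ again, starting from Wang's reduction to a quartic on $S^{2p+1}$. The local argument in Lemma \ref{poly} adapts the two-parameter Jacobi determinant of \cite{LTY}.

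The proof uses the classification in spheres and has two main steps. First, the symmetry groups of the slices $F(\cdot,y)$ form a bundle over the second sphere. When the degrees are equal, this bundle must account for the tangent bundle of that sphere, and for $g\ge3$ this forces $p=q=7$. Second, on $S^7\times S^7$ we write $F$ in terms of a norm or a $3\times3$ determinant and recover the octonion product from it.

Section \ref{prelim} collects the algebraic and topological tools, and Section \ref{examples} checks the examples. Section \ref{properties} reduces the problem to polynomials and restricts their degrees. Section \ref{class} classifies them.

\section{Preliminaries}\label{prelim}

\subsection{Cartan--M\"unzner polynomials}

Let $m_\pm\ge1$ and $g(m_++m_-)=2(n-1)$. A Cartan--M\"unzner polynomial on $\R^{n+1}$, of degree $g$ and multiplicities $m_\pm$, is a form $f$ of degree $g$ with
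\begin{equation}\label{CM}
|\grad f|^2=g^2|x|^{2g-2},\qquad \Delta f=\tfrac12g^2(m_--m_+)|x|^{g-2}.
\end{equation}
By \cite{Mu}, every connected hypersurface of $S^n$ with constant principal curvatures is open in a level set of such an $f$. One has $g\in\{1,2,3,4,6\}$, and $m_+=m_-$ if $g$ is odd. The focal sets $f^{-1}(\pm1)\subset S^n$ are connected submanifolds of codimension $m_\pm+1$. Along a normal geodesic $f=\cos g\vartheta$, and the focal points are those with $f=\pm1$, of multiplicity $m_\pm$. For $g=2$, $f=\ip{Px,x}$ with $P$ a symmetric involution. We write $K$ for the identity component of the stabilizer of $f$ in $O(n+1)$.

A Clifford system on $\R^{2l}$ consists of symmetric matrices $P_0,\dots,P_m$, $m\ge1$, with $P_iP_j+P_jP_i=2\delta_{ij}I$. The irreducible ones have $l=\delta(m)$, where $\delta(1),\dots,\delta(8)=1,2,4,4,8,8,8,8$ and $\delta(m+8)=16\delta(m)$. They are unique up to conjugation and a simultaneous change of sign. Put $\mu=(\mu_i)$, $\mu_i(x)=\ip{P_ix,x}$. If $l=m\in\{2,4,8\}$, then $|\mu(x)|=|x|^2$ and $\mu$ is called a Hopf map. If $l\ge m+2$, then
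\[ f=|x|^4-2|\mu(x)|^2 \]
is a Cartan--M\"unzner polynomial with $(m_+,m_-)=(m,l-m-1)$, said to be of FKM type \cite{FKM}.

The classification \cite{CR,DN,CCJ,Chi,Mi2} states that, for $g\ge3$, either $\pm f$ is of FKM type or $f$ is one of the following homogeneous examples, up to sign and congruence. In these examples $K$ is the isotropy group of a symmetric space of rank two \cite{Da}, listed up to finite covering.
\begin{center}\small
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
$g$&3&3&3&3&4&4&6&6\\ \hline
$m_\pm$&1&2&4&8&$2,2$&$4,5$&1&2\\ \hline
$n$&4&7&13&25&9&19&7&13\\ \hline
$K$&$SO(3)$&$SU(3)$&$Sp(3)$&$F_4$&$Sp(2)$&$U(5)$&$SO(4)$&$G_2$\\ \hline
\end{tabular}
\end{center}
The FKM polynomials with $(m,l)=(2,4),(5,8),(6,8)$ are, up to sign, congruent to those with $(m,l)=(1,4),(2,8),(1,8)$ \cite{FKM}. We call a Clifford system with $l\ge m+2$ \emph{reduced} if it is not of one of the former three types.

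\begin{lemma}\label{sym}
For the FKM polynomial of a reduced system, $K=Spin(m+1)\cdot C$. Here $Spin(m+1)$ has Lie algebra $\Span\{P_iP_j:i<j\}$, and $C$ is the identity component of the group of isometries commuting with all $P_i$.
\end{lemma}

\begin{proof}
Either $l\ge2m$ or $(m,l)=(9,16)$. The latter example is homogeneous, with $K=Spin(10)\cdot U(1)$ \cite{FKM,Da}. Let $l\ge2m$. The complex zero set of $\mu$ has codimension $m+1$ wherever the $P_ix$ are independent. At any other point, $Px=0$ for some $P\ne0$ in the complex span of the $P_i$. Then $P^2=0$ and $P$ has rank $l$, so such points form a set of dimension at most $l+m-1\le 2l-m-1$. Hence $\mu_0,\dots,\mu_m$ is a regular sequence.

If $Z$ is in the Lie algebra of $K$, then $\sum\mu_i\,Z\mu_i=0$. This syzygy is a Koszul syzygy, so $Z\mu_i=\sum c_{ij}\mu_j$ with $(c_{ij})$ constant and skew. After subtracting an element of $\mathfrak{spin}(m+1)$, $Z$ commutes with all $P_i$.
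\end{proof}

\subsection{Results from topology}

Let $\tau_n\in\pi_{n-1}(SO(n))$ be the clutching class of $TS^n$. We use the following known facts.
\begin{itemize}
\item[(T1)] If $b<2^j\le a$ for some $j$, every polynomial map $S^a\to S^b$ is constant (Wood \cite{Wo}).
\item[(T2)] If $n+1$ is an odd multiple of $2^{4a+b}$, $0\le b\le3$, the maximal number of independent vector fields on $S^n$ is $\Span S^n=8a+2^b-1$ \cite{Ad}. So $\tau_n$ comes from $\pi_{n-1}(SO(j))$ only if $n-j\le\Span S^n$. For odd $n\ne1,3,7$ it has order two. If moreover $n\equiv7\pmod 8$, it generates $\pi_{n-1}(SO(n))$, by Bott periodicity.
\item[(T3)] A map $S^{l-1}\times S^{l-1}\to S^{l-1}$ with both degrees odd exists only for $l=1,2,4,8$ \cite{Ad}.
\item[(T4)] The image of $\pi_7(Sp(2))\to\pi_7(S^7)$ has index $12$, and $\pi_{11}(Sp(2))=\Z_2$ \cite{MT}.
\item[(T5)] There are primitive classes $\xi_j\in H^j(SO(n+1);\Z_2)$, $1\le j\le n$, with $Sq^i\xi_j=\binom ji\xi_{i+j}$, and $\xi_n$ is the pull-back of the generator of $H^n(S^n;\Z_2)$. The mod $2$ cohomology rings of $Sp(2)$, $SU(5)$, $G_2$, $F_4$ are generated in odd degrees. Their primitive elements have degrees $\{3,7\}$, $\{3,5,7,9\}$, $\{3,5,6\}$, $\{3,5,6,15,23\}$, respectively \cite{Bo}.
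\end{itemize}

\subsection{Representations that carry the tangent bundle}

Let $\rho:H\to SO(n+1)$ be a representation of a compact connected group, and let $x_0\in S^n$ have an orbit of codimension at least $2$. Put $\varepsilon(A)=Ax_0$ and choose $z\in S^n$ with $-z\notin Hx_0$. Then $\rho$ takes values in $\varepsilon^{-1}(S^n\setminus\{-z\})$, which deformation retracts onto $\varepsilon^{-1}(z)\cong SO(n)$. This gives a map $r:H\to SO(n)$. Its homotopy class does not depend on $z$, since the complement of the orbit is connected. We say that $H$ \emph{carries} $\tau_n$ if $\tau_n\in r_*\pi_{n-1}(H)$.

Let $\alpha:S^{n-1}\to H$, and suppose that $\phi:D^n\to SO(n+1)$ extends $\rho\alpha$. Let $d(\phi)$ be the degree of $\varepsilon\phi:(D^n,S^{n-1})\to(S^n,S^n\setminus\{-z\})$. The homotopy sequence of $\varepsilon$ gives
\begin{equation}\label{deg}
r_*\alpha=\pm d(\phi)\,\tau_n,
\end{equation}
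and shows that $\phi$ exists whenever $r_*\alpha$ is a multiple of $\tau_n$.

\begin{lemma}\label{sum}
Suppose that $\R^{n+1}=V_1\oplus\dots\oplus V_s$ is an invariant orthogonal splitting with all $\dim V_j<n$, and that $x_0\in V_1$. Then $r_*$ is the sum of the homomorphisms induced by $H\to SO(V_j)\subset SO(n)$, where the inclusions are the standard ones.
\end{lemma}

\begin{proof}
We may take $H=\prod SO(V_j)$ and treat each factor separately. For $j\ge2$ take $z=x_0$. For $j=1$ take $z\in V_2$, and let $R_t$, $0\le t\le\pi/2$, rotate $x_0$ to $z$ in their common plane. Then $AR_tx_0\ne-z$ for $A\in SO(V_1)$, so $r$ is homotopic to $A\mapsto R_{\pi/2}^{-1}AR_{\pi/2}$. Finally, all standard inclusions of a given $SO(j)$, $j<n$, in $SO(n)$ are homotopic.
\end{proof}

\begin{lemma}\label{exc}
For the examples in the table with $n\ne7$, and any focal point $x_0$, the group $K$ does not carry $\tau_n$.
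\end{lemma}

\begin{proof}
Suppose $r_*\alpha=\tau_n$, so that $\rho_*\alpha=0$. For $n=4$ the map $\pi_3(SO(3))\to\pi_3(SO(5))$ is injective, which gives $\tau_4=0$, a contradiction.

Otherwise $n$ is odd. We may replace $K$ by the simply connected cover $H$ of its semisimple part. We may further replace $Sp(3)$ by $Sp(2)$. Indeed, $\pi_{11}(Sp(3))=\Z$, so by (T4) the boundary map $\pi_{12}(S^{11})\to\pi_{11}(Sp(2))$ is an isomorphism, and hence $\pi_{12}(Sp(2))\to\pi_{12}(Sp(3))$ is onto.

Choose $\phi$ as in \eqref{deg}; then $d(\phi)$ is odd. Together, $\rho$ and $\phi$ define a map $Y=H\cup_\alpha D^n\to SO(n+1)$. Since $n-1$ is even, (T5) shows that $\alpha^*$ vanishes on $H^{n-1}(H;\Z_2)$. So the cell defines a nonzero class in $H^n(Y;\Z_2)$, and this class is the pull-back of $\xi_n$. Now take
\begin{gather*}
(H,n,j)=(Sp(2),9,5),\ (Sp(2),13,11),\ (G_2,13,11),\\
(SU(5),19,15),\ (F_4,25,21).
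\end{gather*}
In each case $\binom j{n-j}$ is odd, so $\xi_n=Sq^{n-j}\xi_j$. The class $\rho^*\xi_j$ is primitive, hence zero by (T5), and $H^j(Y;\Z_2)$ injects into $H^j(H;\Z_2)$. So $\xi_n$ pulls back to zero, a contradiction.
\end{proof}

For a Clifford system, let $W_\pm$ be the eigenspaces of $P_0$, and split $\R^{2l}$ into irreducible systems $V_1,\dots,V_s$. A unit vector in $V_1\cap W_+$ is a focal point of the FKM polynomial.

\begin{lemma}\label{fkm}
For a reduced system with $n=2l-1\ne7$, and $x_0\in V_1\cap W_+$, the group $K$ does not carry $\tau_n$.
\end{lemma}

\begin{proof}
Suppose that it does. By Lemma \ref{sym}, $r_*\pi_{n-1}(K)$ is the sum of the contributions of $C$ and of $H=Spin(m+1)$. The representations of $C$ on $W_+$ and $W_-$ are equivalent via $P_1$. By Lemma \ref{sum}, $C$ contributes only doubles of classes coming from $SO(l)$.

Let $s\ge2$. Then $\dim V_j\le l$, so $\tau_n$ comes from $SO(l)$. By (T2), $l=8$. Then $m\le4$, the number $s=8/\delta(m)$ is even, and the $V_j$ are equivalent representations of $H$. So $\tau_{15}\in2\pi_{14}(SO(15))=0$, which is false.

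Let $s=1$. Then $m\ge9$ and $n\equiv7\pmod8$, so $\pi_{n-1}(SO(n))=\Z_2$ and $H$ itself carries $\tau_n$. The pair $(SO(n),SO(j))$ is $(j-1)$-connected, so for $m\ge11$ the map $r$ deforms into $SO(\dim H+1)$. This contradicts (T2), since then $2\delta(m)-2-\frac12m(m+1)>\Span S^n$. (The closest case is $m=12$, where $48>15$.)

For $m=9,10$ we use Adams's $e$-invariant. Here $\rho$ is the complex half-spin or spin representation $\Delta$ on $\C^l$, with $l=16$ or $32$. Let $\alpha$ be an element of the finite group $\pi_{2l-2}(H)$. As $\pi_{2l-2}(SU(l))=0$, we can choose $\phi$ in \eqref{deg} with values in $SU(l)$. It suffices to show that $d(\phi)$ is even.

Put $Y=H\cup_\alpha D^n$. Since $\alpha$ has finite order, the sequence
\[ 0\to\widetilde{KU}(S^{2l})\to\widetilde{KU}(\Sigma Y)\to\widetilde{KU}(\Sigma H)\to0 \]
is exact, and so is its analogue in rational cohomology. A complex representation $V$ of $H$ defines a bundle on $\Sigma H$ by clutching. Its reduced Chern character lies in the degrees $2d_j<2l$, where the $d_j$ are the degrees of the basic invariants of the Weyl group. So $ch_l$ of an extension to $\Sigma Y$ is a rational multiple of the class of the cell. Let $e(V)\in\mathbb Q/\Z$ be this multiple. Products vanish on a suspension, so Newton's formulas give
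\begin{gather*}
e(\Delta)=\pm\frac{d(\phi)}{(l-1)!},\qquad e(\psi^kV)=k^le(V),\\
e(\Lambda^jV)=e(V)\sum_{k=1}^j(-1)^{k-1}\binom{\dim V}{j-k}k^{l-1}.
\end{gather*}

For $m=10$ the $d_j$ are $2,4,6,8,10$. The group $\widetilde{KU}(\Sigma H)$ is torsion free \cite{Ho}, so $\prod_j(\psi^3-3^{d_j})$ kills the reduced class of $\Delta$. Hence $\prod_j(3^{32}-3^{d_j})$ kills $e(\Delta)$. This integer has $2$-adic valuation $3+4+3+5+3=18$, while $31!$ has valuation $26$. So $d(\phi)$ is even.

For $m=9$ let $V$ be the vector representation, and consider only $2$-primary components. Modulo $2^{10}$ we have $3^{15}\equiv619$ and $5^{15}\equiv397$. The coefficients of $e(V)$ in $e(\Lambda^3V)$, $e(\Lambda^4V)$, $e(\Lambda^6V)$ are therefore congruent to $664$, $166$, $678$. From $\Lambda^4V\cong\Lambda^6V$ we get $2^9e(V)=0$. From $\Lambda^2\Delta\cong\Lambda^3V$ we get $(16-2^{15})e(\Delta)\in8\Z\,e(V)$. Thus $2^{10}e(\Delta)=0$. Since $2^{11}$ divides $15!$, again $d(\phi)$ is even.
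\end{proof}

\section{Examples of Isoparametric Functions on $S^p\times S^q$}\label{examples}

Call a polynomial $F(x,y)$ of bi-degree $(g_1,g_2)$ \emph{admissible} if, for all unit vectors $x$ and $y$, the slices $F(\cdot,y)$ and $F(x,\cdot)$ are Cartan--M\"unzner polynomials with the same multiplicities $m_\pm$. Then
\begin{equation}\label{dims}
2(p-1)=g_1(m_++m_-),\qquad 2(q-1)=g_2(m_++m_-).
\end{equation}
On $S^p(r_1)\times S^q(r_2)$, the square norm of the gradient of $F$ is $(g_1^2r_1^{-2}+g_2^2r_2^{-2})(1-F^2)$, and its Laplacian is an affine function of $F$. So $F$ is isoparametric for all radii.

The functions (A) are clearly isoparametric. The functions (B), (D) and (E) are admissible, since their slices are unit linear forms or quadratic forms of traceless involutions. The function (F) is admissible because multiplication by a unit octonion is an isometry. If $G$ is a function (C), its slices are the quadratic forms of orthogonal projections of rank $k$, so $2G-|x|^2|y|^2$ is admissible.

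\begin{remark}
Example (E) is not congruent to an example (C). The multiplicities would force $k=8$. For (E), the differential of $y\mapsto F(\cdot,y)$ on $S^{15}$ has a $7$-dimensional kernel everywhere. For (C), a vector $\eta\perp y$ in this kernel satisfies $E_i\eta\in L=\Span\{E_0y,\dots,E_7y\}$ for all $i$, including $i=0$. A $7$-dimensional kernel would thus make $L$ a submodule for $Cl_7$. But $Cl_7$ acts on each irreducible module as the full matrix algebra, so a generic $y$ generates all of $\R^{16}$.
\end{remark}

\section{Properties of Isoparametric Hypersurfaces in $S^p\times S^q$}\label{properties}

\subsection{Isoparametric polynomials}

\begin{lemma}\label{poly}
A connected isoparametric hypersurface $M$ is open in a regular level set of a function (A) or of an admissible polynomial.
\end{lemma}

\begin{proof}
Let $\theta$ be the signed distance from a small piece of $M$. Write its partial gradients on the unit spheres as $au$ and $bv$, with $a,b\ge0$ and $u,v$ unit vectors. Then $a^2/r_1^2+b^2/r_2^2=1$, and $a,b$ are constant along normal geodesics. By hypothesis, the Jacobian $j(\lambda)$ of the normal exponential map at distance $\lambda$ is the same at all points of the piece. It is an entire function of $\lambda$.

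At a given point let $S$ be the shape operator and $\Omega^2$ the Jacobi operator on $TM$. The eigenvalues of $\Omega\ge0$ are $a/r_1^2$, $b/r_2^2$, $0$, with multiplicities $p-1$, $q-1$, $1$. We have
\[ j(i\sigma)=\det(\Omega^{-1}\sinh\sigma\Omega)\,\det(\Omega\coth\sigma\Omega-iS). \]
For $\sigma\ge1$ the modulus of the last factor lies between $\sigma^{1-p-q}$ and a constant. Hence
\[ \lim_{\sigma\to\infty}\sigma^{-1}\log|j(i\sigma)|=(p-1)a/r_1^2+(q-1)b/r_2^2 . \]
A line meets an ellipse in at most two points, so $a$ and $b$ are constant. If $ab=0$, then $M$ is locally a product and we obtain (A). Assume $ab\ne0$.

As $a$ and $b$ are constant, $(u,0)$ and $(0,v)$ lie in the kernel of the Hessian of $\theta$. So these fields are geodesic and commute. Their joint flow is
\[ \Psi_{s,t}(x,y)=(x\cos s+u\sin s,\ y\cos t+v\sin t), \]
and $\theta\circ\Psi_{s,t}=\theta+as+bt$. At a point of $M$ its Jacobian is
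\[ D(s,t)=\det(\cos Z+\sin Z\,\Lambda^{-1}B). \]
Here $Z=\mathrm{diag}(sI_{p-1},tI_{q-1})$, $\Lambda=\mathrm{diag}(aI_{p-1},bI_{q-1})$, and $B$ is the symmetric matrix of the Hessian on $u^\perp\oplus v^\perp$, computed on the unit spheres.

Write $(s,t)=\lambda(a/r_1^2,b/r_2^2)+\sigma(b,-a)$, so that $\lambda=as+bt$. The flow in $\sigma$ preserves $M$, and the flow in $\lambda$ is the normal flow. Hence $D(s,t)=j(\lambda)D(b\sigma,-a\sigma)$, and this identity extends to $\C^2$. If $s$ and $t$ have positive imaginary parts, then $\Lambda\cot Z+B$ has negative definite imaginary part, so $D(s,t)\neq0$. Taking $\mathrm{Im}\,\lambda$ large shows that $D(b\sigma,-a\sigma)$ has no complex zeros. It is of exponential type, and real and bounded on $\R$, so it equals $1$. Therefore
\[ D(s,t)=j(as+bt). \]

Now $D(s,0)$ and $D(0,t)$ are the Jacobians of the normal exponential maps of the two slices of $M$. So all slices have constant principal curvatures, and their focal points and multiplicities are given by the zeros of the one function $j$. These zeros form a progression $\theta_0+\kappa\Z$. The function $F=\cos(\pi(\theta-\theta_0)/\kappa)$ restricts on each slice to its Cartan--M\"unzner polynomial. Being a form of fixed degree in each variable separately, $F$ is locally the restriction of a bi-homogeneous polynomial. Equations \eqref{CM} for its slices persist by analyticity, so it is admissible. The polynomials obtained from overlapping pieces of $M$ agree up to sign, and the lemma follows.
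\end{proof}

\subsection{The bundle of slices}

Let $F$ be admissible. Put $M_\pm=F^{-1}(\pm1)$ and $M_0=F^{-1}(0)$ in $S^p\times S^q$. Fix $y_0\in S^q$ and let $f=F(\cdot,y_0)$, with group $K$. We write $N_\pm,N_0\subset S^p$ for the corresponding level sets of $f$.

In each dimension the Cartan--M\"unzner polynomials form finitely many compact orbits. So all slices $F(\cdot,y)$ lie in the $SO(p+1)$-orbit of $f$. Regard $S^q$ as $D^q/S^{q-1}$ with base point $y_0$. Homotopy lifting gives a map
\begin{equation}\label{lift}
\phi:(D^q,S^{q-1})\to(SO(p+1),K),\qquad F(\phi(y)x,y)=f(x).
\end{equation}
Thus $M_\pm$ and $M_0$ are bundles over $S^q$ with fibres $N_\pm$ and $N_0$. Their clutching class is $\alpha=[\phi|_{S^{q-1}}]\in\pi_{q-1}(K)$, and it becomes trivial in $SO(p+1)$. By symmetry, $M_\pm$ and $M_0$ are also bundles over $S^p$.

\subsection{Unequal degrees}

\begin{lemma}\label{unequal}
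If $g_1>g_2$, then $(g_1,g_2)=(2,1)$.
\end{lemma}

\begin{proof}
Suppose $g_1\ge3$. By \eqref{dims}, $p>q$. The fibres of $M_0$ and $M_\pm$ over $S^p$ have dimension less than $q$, so $H^q(M_0)=H^q(M_\pm)=0$ with any coefficients. In the Wang sequence over $S^q$, the derivation $w:H^{q-1}(N_0;\mathbb Q)\to H^0(N_0;\mathbb Q)$ is therefore onto. Let $w(c)=1$. If $q-1$ were even, then $w(c^k)=kc^{k-1}$ would contradict the nilpotence of $c$. So $q-1=g_2(m_++m_-)/2$ is odd.

Also, for fixed $y$, the Euclidean gradient $x\mapsto g_2^{-1}\grad^yF(x,y)$ is a nonconstant polynomial map $S^p\to S^q$. By (T1), there is no power of $2$ in $(q,p]$.

If $g_2$ is odd, then $m_+=m_-$ is odd, so it equals $1$ by the classification. The case $g_2=1$ has $q=2$ and $p\ge4$, which we have just excluded. If $g_2=3$, then $g_1=4$ or $6$. Since $F(x,-y)=-F(x,y)$, the polynomial $f$ is congruent to $-f$. But the two focal submanifolds are not congruent: for $g_1=4$ they are $SO(3)$ and $(S^1\times S^2)/\pm1$, and for $g_1=6$ see \cite{Mi1}.

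If $g_2$ is even, then $g_2=2$ and $m_++m_-$ is odd. So $g_1=4$ and $(p,q)=(2l-1,l)$. The multiplicities $4,5$ are excluded because $10<16\le19$. Hence, up to sign, $f$ comes from a reduced Clifford system. Orthogonal projection to $W_+$, suitably scaled, is a sphere bundle $\pi:N_+\to S^{l-1}$ with fibre $S^{l-m-1}$. By the Gysin sequence, $\pi^*$ is onto $H^{l-1}(N_+;\Z_2)$.

Fix $x_0\in N_+$. The Wang map $H^{l-1}(N_+;\Z_2)\to\Z_2$ is evaluation on the sphere $\alpha x_0$, and it is onto. So $\pi(\alpha x_0)$ has odd degree. Applying (T3) to $(\xi,\eta)\mapsto\pi(\alpha(\xi)\alpha(\eta)x_0)$ gives $l=4$ or $8$.

If $(m,l)=(4,8)$, then $K$ is covered by a product of copies of $Sp(1)$ and $Sp(2)$. By (T4), the degree is even. In the other cases $\pi_{l-1}(Spin(m+1))$ is finite. The degree is then the Euler number of the bundle $E$ over $S^l$ defined by the action on $W_+$ of the $C$-component of $\alpha$. As $\alpha$ is trivial in $SO(2l)$, the class of $E\oplus E$ in $\widetilde{KO}(S^l)=\Z$ is torsion. So $E$ is stably trivial and its Euler number is even. Both cases are contradictory.
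\end{proof}

\subsection{Equal degrees}

\begin{lemma}\label{carry}
Let $g_1=g_2=g\ge2$ and $p=q=n$. Then $K$ carries $\tau_n$, for every focal point $x_0$ of $f$. If $g\ge3$, then $n=7$.
\end{lemma}

\begin{proof}
Say $x_0\in N_+$. The fibre $N_+$ is connected and has dimension at most $n-2$. So $H_n(M_+)\cong H_n(M_+,N_+)\cong\Z$, and the second projection maps this group isomorphically onto $H_n(S^n)$. By symmetry, so does the first projection.

With $\phi$ as in \eqref{lift}, the disc $y\mapsto(\phi(y)x_0,y)$ generates $H_n(M_+,N_+)$. Its first projection therefore generates $H_n(S^n,N_+)\cong H_n(S^n)$. That is, $d(\phi)=\pm1$, and $K$ carries $\tau_n$ by \eqref{deg}. The last assertion follows from Lemmas \ref{exc} and \ref{fkm}.
\end{proof}

\section{Classification of Admissible Polynomials}\label{class}

\subsection{The cases of bi-degree $(1,1)$ and $(2,1)$}\label{low}

In bi-degree $(1,1)$, $F=\ip{x,Ay}$ with $A$ orthogonal, which gives (B), as in \cite{Wa}. In bi-degree $(2,1)$, $F=\sum_{i=0}^q y_i\ip{P_ix,x}$, where $\sum y_iP_i$ is an involution for every unit $y$. So the $P_i$ form a Clifford system, and $p+1=2q$ by \eqref{dims}. Hence $\delta(q)$ divides $q$. This forces $q\in\{2,4,8\}$ and gives (D).

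\subsection{The case of bi-degree $(2,2)$}

\begin{lemma}\label{two}
An admissible polynomial of bi-degree $(2,2)$ is congruent, up to sign, to (E) or to $2G-|x|^2|y|^2$ with $G$ as in (C).
\end{lemma}

\begin{proof}
Put $l=p+1$ and $G=(|x|^2|y|^2+F)/2$. The slices of $G$ are the quadratic forms of projections of some rank $k$, with $2\le k\le l-2$. Changing the sign of $F$, assume $k\ge l/2$. With $z=(x,y)$ we have $|\grad G|^2=4|z|^2G$ and $\Delta G=2k|z|^2$. So $\tilde f=|z|^4-8G$ is a Cartan--M\"unzner quartic on $\R^{2l}$ with multiplicities $(k-1,l-k)$. There are three cases.

\smallskip
\textbf{Case I}: $\tilde f$ is in the table. Then $(k,l)=(3,5)$, $(5,10)$ or $(6,10)$. The slices of $F$ have $K=SO(k)\times SO(l-k)$. By Lemmas \ref{carry} and \ref{sum}, $\tau_{l-1}$ comes from $SO(k)$. This contradicts $\Span S^4=0$ or $\Span S^9=1$.

\smallskip
\textbf{Case II}: $\tilde f$ is of FKM type. Then $4G=\sum_{i=0}^{k-1}\ip{P_iz,z}^2$. Since $G$ vanishes on $\R^l\times0$ and on $0\times\R^l$, the $P_i$ are off-diagonal. So $G=\sum\ip{x,E_iy}^2$ with $E_i^tE_j+E_j^tE_i=2\delta_{ij}I$. An orthogonal change of $x$ makes $E_0=I$, and we obtain (C).

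\smallskip
\textbf{Case III}: $-\tilde f$ is of FKM type. Then $|\mu(z)|^2=|z|^4-4G$ for a system $P_0,\dots,P_m$ with $m=l-k\le l/2$. Let $A_i$ be the upper left block of $P_i$ and $a(x)=\mu(x,0)$, so that $|a(x)|=|x|^2$. After rotating the system, we may assume that the $+1$-eigenspace $U$ of $A_0$ is nonzero.

If $U=\R^l$, then $P_0=\mathrm{diag}(I,-I)$ and the other $P_i$ are off-diagonal. As in Case II, $|x|^2|y|^2-G$ is then of type (C).

Otherwise, for $v\in U$ and $w\in U^\perp$ write
\[ a(v+w)=\big(|v|^2+\ip{A_0w,w},\ 2b(v,w)+c(w)\big)\in\R\oplus\R^m, \]
with $b$ bilinear and $c$ quadratic. The identity $|a(x)|^2=|x|^4$ gives
\begin{gather*}
2|b(v,w)|^2=|v|^2(|w|^2-\ip{A_0w,w}),\qquad \ip{b(v,w),c(w)}=0,\\
\ip{A_0w,w}^2+|c(w)|^2=|w|^4.
\end{gather*}
So $b$ has no zero divisors, and $\dim U,\dim U^\perp\le m$. As $l\ge2m$, both dimensions equal $m$. Hence $b(\cdot,w)$ is onto for $w\neq0$, so $c=0$, $A_0=-I$ on $U^\perp$, and $|b(v,w)|=|v||w|$. Thus $a$ is a Hopf map and $A_i^2=I$.

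Now $P_i^2=I$ forces every $P_i$ to be block diagonal, and the lower blocks define a second Hopf map $a'(y)$. This gives $F=-\ip{a(x),a'(y)}$, which is congruent to $\pm\ip{h(x),h(y)}$. For $m=8$ this is (E). For $m=2,4$ it is of type (C), since $\ip{h(x),h(y)}=2|\ip{x,y}_{\mathbb F}|^2-|x|^2|y|^2$ for the Hermitian product over $\mathbb F=\C,\mathbb H$.
\end{proof}

\subsection{The case of bi-degree $(4,4)$}

From now on $p=q=7$ and $g\ge3$. By Hurwitz's theorem, a bilinear product on $\R^8$ with $|x\cdot y|=|x||y|$ becomes the octonion product after orthogonal changes of coordinates in its arguments and its value. So, to obtain (F), it suffices to write $F$ as a function of such a product.

\begin{lemma}\label{biquad}
Let $\mu_0,\dots,\mu_s$, $s\ge1$, be forms of bi-degree $(2,2)$ on $\R^8\times\R^8$ that define a Clifford system on every slice, in each variable. Then all $\mu_i$ are quadratic forms in a single product $x\cdot y$ with $|x\cdot y|=|x||y|$.
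\end{lemma}

\begin{proof}
Write $\mu_i=\ip{P_i(y)x,x}$. The form $\mu_0$ is admissible and its slices are traceless. By Lemma \ref{two}, we may assume that the $+1$-eigenspace of $P_0(y)$ is spanned by $y,E_1y,E_2y,E_3y$. If $E_1E_2E_3=\pm I$, this space is the quaternionic line through $y$. Then $y\mapsto(y,P_1(y)y)$ is a section of $Sp(2)\to S^7$, contradicting (T4).

So $\R^8$ is the sum of the two inequivalent irreducible $Cl_3$-modules, and $E_1,E_2,E_3$ extend to a representation $E_1,\dots,E_7$ of $Cl_7$. Define $x\cdot y=T_yx=(\ip{x,E_iy})_{i=0}^7$. For unit $y$, the map $T_y$ is orthogonal and $T_yP_0(y)T_y^t=\mathrm{diag}(I_4,-I_4)$. For $i\ge1$, the matrix $T_yP_i(y)T_y^t$ is then off-diagonal. Its upper right block is a polynomial map $S^7\to O(4)$, whose columns are constant by (T1).
\end{proof}

Let $X=\{x\in\C^8:\sum x_i^2=1\}$. It is homotopy equivalent to $S^7$, and $\C[X]$ is the ring of complex polynomial functions on $S^7$. The graded ring of $\C[X]$ for the degree filtration is the ring $\C[x]/(|x|^2)$ of the null cone. Both rings are factorial and have only constant units. In particular $\operatorname{Pic}X=0$.

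Fix $x_1\in S^7$ and let $f'=F(x_1,\cdot)$, with group $K'$. The orbit $SO(8,\C)f'$ is closed, because $f'$ is real \cite{Bi}. It contains $F(x,\cdot)$ for $x\in S^7$, hence for all $x\in X$. As $X$ is simply connected, the component $\mathcal P$ through $(x_1,I)$ of
\[ \{(x,T)\in X\times SO(8,\C):F(x,Ty)=f'(y)\text{ for all }y\} \]
is an algebraic principal $K'_{\C}$-bundle over $X$. It is defined over $\R$.

\begin{lemma}\label{four}
An admissible polynomial of bi-degree $(4,4)$ is of type (F).
\end{lemma}

\begin{proof}
Up to sign, all slices are of FKM type with $(m,l)=(1,4)$. So each slice of $G=(|x|^4|y|^4-F)/2$ is the product of two conjugate irreducible quadratic forms of rank $4$. The connected group $K'_\C$ preserves each factor up to scale. Through $\mathcal P$, the factors thus define two line bundles on $X$, which are trivial. Since units are constant, we obtain $G=Q\bar Q$ with $Q\in\C[X][y]$ quadratic in $y$. Degrees in $x$ add under multiplication, so $Q$ has degree at most $2$ in $x$.

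Write $Q=\mu_0+i\mu_1$. For each $x\in S^7$, the forms $\mu_0(x,\cdot)$, $\mu_1(x,\cdot)$ define a Clifford system. By unique factorization, $Q(-x,y)$ is a constant multiple of $Q$ or of $\bar Q$. After multiplying $Q$ by a phase, each $\mu_i$ is therefore even or odd in $x$. An odd one would be linear in $x$ and would give a Clifford system of eight matrices on $\R^8$, which does not exist. So both are forms of bi-degree $(2,2)$. Unique factorization in the slices $G(\cdot,y)$ shows that they also define Clifford systems in the first variable. Now apply Lemma \ref{biquad}.
\end{proof}

\subsection{The cases of bi-degree $(3,3)$ and $(6,6)$}

Let $J$ be the space of traceless $3\times3$ matrices that are Hermitian if $g=3$, and real symmetric if $g=6$, with $|A|^2=\frac16\tr A^2$. In this subsection, a \emph{standard map} $h:\R^8\to J$ is a linear isometry if $g=3$, and a Hopf map if $g=6$. The Cartan--M\"unzner polynomials of degree $g$ on $\R^8$ are the functions $f=\frac12\det h$ \cite{CR,DN,Mi1}. The map $h$ is equivariant for an action of $K$ on $J$ by conjugation. On $X$, its characteristic polynomial is $t^3-3t-2f$.

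The next lemma shows that this determinantal representation is unique. It uses the spectral correspondence of \cite{BNR}.

\begin{lemma}\label{spectral}
Let $A$ be an endomorphism of an algebraic vector bundle $\mathcal W$ of rank $3$ on $X$, with characteristic polynomial $t^3-3t-2f$. Suppose that over $S^7$ it is Hermitian for some metric, and, if $g=6$, real for some real structure. Then $(\mathcal W,A)$ is isomorphic to $(X\times\C^3,h)$ or $(X\times\C^3,h^t)$. The isomorphism is unique up to a constant factor. If $g=3$, these two pairs are not isomorphic to each other.
\end{lemma}

\begin{proof}
Let $\tilde K$ be the simply connected cover of the semisimple group $K_\C$. Then $\C[X]^{\tilde K}=\C[f]$, and each level set $\{f=c\}\subset X$ with $c\ne\pm1$ is a single orbit \cite{KR}. Any factor of $f-c$ is invariant, so $f-c$ is prime for every $c$. The critical set of $f$ lies in $\{f=\pm1\}$, and hence has codimension at least $2$. Let $X^\circ$ be its complement, and put
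\[ \mathcal D=\{(x,t)\in X^\circ\times\C:t^3-3t=2f(x)\}. \]
This variety is smooth. The function $t:\mathcal D\to\C$ is a surjective submersion with irreducible fibres, almost all of which are orbits. So every invariant prime divisor of $\mathcal D$ is a fibre of $t$, and is principal. A unit on $\mathcal D$ is invariant, hence a function of $t$, hence constant.

Since $\mathcal D$ is smooth, $t-A$ has corank one on it. Its cokernel is a line bundle $\mathcal L_A$ whose direct image on $X^\circ$ is $\mathcal W$, with $t$ acting as $A$. Isomorphisms of pairs over $X^\circ$ correspond to isomorphisms of these line bundles, and they extend to $X$. This proves uniqueness.

Embed $N_0=\{f=0\}\cap S^7$ in the fibre $t=\sqrt3$. We claim that a line bundle $\mathcal L$ on $\mathcal D$ is trivial if it is topologically trivial on $N_0$. It has a $\tilde K$-linearization \cite{KKLV}. The manifold $N_0$ is an orbit of the simply connected compact form of $\tilde K$, so topological triviality means that the isotropy group acts trivially on the fibre of $\mathcal L$. Thus $\mathcal L$ has a nonzero invariant section on the orbit $t=\sqrt3$. By reductivity, this extends to an invariant section on the affine open set $\{f\ne\pm1\}$ of $\mathcal D$. Its divisor on $\mathcal D$ is invariant, hence principal, and the claim follows.

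On $N_0$, the bundle $\mathcal L_A$ is the eigenline of the largest eigenvalue of $A$. This eigenline extends over $S^7\setminus N_-$. By the Thom isomorphism, it is determined by its restriction to one normal sphere of $N_-$, through $c_1$ if $g=3$ and through $w_1$ if $g=6$. On a small normal disc, the two largest eigenvalues of $A$ have a gap comparable to the distance from $N_-$. The traceless part of the corresponding $2\times2$ block is therefore a local diffeomorphism from the disc to $\R^3$ (if $g=3$) or $\R^2$ (if $g=6$). So the restriction has $c_1=\pm1$, or is the M\"obius bundle. The same holds for $h$ and $h^t$, and their Chern classes are opposite when $g=3$. The claim now gives $\mathcal L_A\cong\mathcal L_h$ or $\mathcal L_A\cong\mathcal L_{h^t}$.
\end{proof}

\begin{lemma}\label{threesix}
An admissible polynomial of bi-degree $(3,3)$ or $(6,6)$ is of type (F).
\end{lemma}

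\begin{proof}
Write $f'=\frac12\det h'$. The bundle of algebras $\mathcal A=\mathcal P\times_{K'_\C}M_3(\C)$ has the form $\operatorname{End}\mathcal W$, because $H^2(X;\Z_3)=0$. It inherits the adjoint operation, covering complex conjugation of $X$. If $g=6$, it also inherits transposition. The formula $\nu(x,y)=[(x,T),h'(T^{-1}y)]$ defines sections $\nu(\cdot,y)$ of $\mathcal A$ with $F=\frac12\det\nu$.

For each unit $y$, apply Lemma \ref{spectral} to $\nu(\cdot,y)$. We obtain a standard map $h_y$ and an isomorphism of algebra bundles $\Phi_y:\mathcal A\to X\times M_3(\C)$ with $\Phi_y\nu(\cdot,y)=h_y$. Given $h_y$, this isomorphism is unique, since $\operatorname{Pic}X=0$ makes all automorphisms inner. By uniqueness, it respects the adjoint and, if $g=6$, transposition. Fix $y_0$ and put
\[ \mu(x,y)=\Phi_{y_0}\nu(x,y),\qquad h=h_{y_0}. \]
Then $\mu$ is polynomial, $F=\frac12\det\mu$, and $\mu(x,y_0)=h(x)$. Moreover, $\mu(x,\cdot)$ is a standard map for every $x\in S^7$.

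\smallskip
\textbf{The case $g=6$.} The automorphism $\Phi_{y_0}\Phi_y^{-1}$ is given by a polynomial map $S^7\to SO(3)$, which is constant by (T1). So $\mu(\cdot,y)$ is also a Hopf map for every unit $y$. Hence $\mu$ has bi-degree $(2,2)$, and Lemma \ref{biquad} applies to its five components.

\smallskip
\textbf{The case $g=3$.} We show that $\mu$ is linear in $x$. It is then a product with $|\mu(x,y)|=|x||y|$, which proves the lemma.

The isometries $\mu(x,\cdot)$ and $-\mu(-x,\cdot)$ pull back the determinant to the same cubic. They therefore differ by a polynomial family of automorphisms or anti-automorphisms of $M_3(\C)$, and this family fixes $h(x)$. By Lemma \ref{spectral}, it is the identity. So $\mu$ is odd in $x$.

Fix $y$, and put $A=h(x)$ and $B=\mu(x,y)$. On $S^7$, the functions $\tr B$, $\tr AB$, $\tr B^2$ are constant. The functions $\tr A^2B$, $\tr AB^2$, $\det B$ are cubic forms, by polarization of $F$. For an orthonormal basis $e_i$ of $\R^8$, the matrices $C_i=\mu(x,e_i)$ form an orthonormal basis of $J$. Hence
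\[ \tr A^2B^2=\tfrac13\tr A^2\,\tr B^2+\tfrac16\sum_i\tr(A^2C_i)\,\tr(B^2C_i) \]
has degree at most $6$ on $S^7$.

Represent $B$ by a form of the least possible odd degree $d$, and suppose $d\ge3$. As forms, all the expressions above then have larger degree than their restrictions to $S^7$, so they are divisible by $|x|^2$. On the null cone we thus have
\begin{equation}\label{null}
\tr A^jB=\tr A^jB^2=0\quad(j=0,1,2),\qquad \det B=0.
\end{equation}
Over the function field of the null cone, $A$ has characteristic polynomial $t^3-2f$. This is irreducible, since a cube root of $f$ would be a $K$-invariant linear form. Its Galois group permutes the eigenlines of $A$ cyclically.

Let $(b_{ij})$ be the matrix of $B$ in an eigenbasis permuted by this group. By \eqref{null}, the diagonals of $B$ and $B^2$ vanish, so $b_{ij}b_{ji}=0$ for all $i,j$. The entries $b_{12},b_{23},b_{31}$ are Galois conjugate, and so are $b_{21},b_{32},b_{13}$. Hence one of these triples vanishes. Since $\det B=b_{12}b_{23}b_{31}+b_{21}b_{32}b_{13}=0$, so does the other. Thus $B$ vanishes on the null cone and is divisible by $|x|^2$, contrary to the choice of $d$. So $d=1$.
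\end{proof}

\begin{proof}[Proof of the Theorem]
The functions (A)--(F) are isoparametric by Section \ref{examples}. Conversely, by Lemma \ref{poly} it remains to consider an admissible polynomial, and $g_1\ge g_2$ by \eqref{dims}. By Lemmas \ref{unequal} and \ref{carry}, its bi-degree is $(1,1)$, $(2,1)$ or $(2,2)$, or it is $(g,g)$ with $g\in\{3,4,6\}$ and $p=q=7$. These cases are settled in Subsection \ref{low} and in Lemmas \ref{two}, \ref{four} and \ref{threesix}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ad} J. F. Adams, On the non-existence of elements of Hopf invariant one, Ann. of Math. 72 (1960); Vector fields on spheres, ibid. 75 (1962).
\bibitem{BNR} A. Beauville, M. S. Narasimhan, S. Ramanan, Spectral curves and the generalised theta divisor, J. Reine Angew. Math. 398 (1989).
\bibitem{Bi} D. Birkes, Orbits of linear algebraic groups, Ann. of Math. 93 (1971).
\bibitem{Bo} A. Borel, Sur l'homologie et la cohomologie des groupes de Lie compacts connexes, Amer. J. Math. 76 (1954).
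\bibitem{CCJ} T. E. Cecil, Q.-S. Chi, G. R. Jensen, Isoparametric hypersurfaces with four principal curvatures, Ann. of Math. 166 (2007).
\bibitem{CR} T. E. Cecil, P. J. Ryan, Geometry of Hypersurfaces, Springer, 2015.
\bibitem{CLY} J. Chen, X. Liu, W. Yang, Isoparametric submanifolds in products of space forms, arXiv:2609.37739.
\bibitem{Chi} Q.-S. Chi, Isoparametric hypersurfaces with four principal curvatures, II, Nagoya Math. J. 204 (2011); III, J. Differential Geom. 94 (2013); IV, ibid. 115 (2020).
\bibitem{Cui} H. Cui, On FKM isoparametric hypersurfaces in $S^n\times S^n$ and new area-minimizing cones, arXiv:2510.14650.
\bibitem{Da} J. Dadok, Polar coordinates induced by actions of compact Lie groups, Trans. Amer. Math. Soc. 288 (1985).
\bibitem{dLP1} R. F. de Lima, G. Pipoli, Isoparametric hypersurfaces of $\mathbb H^n\times\R$ and $S^n\times\R$, arXiv:2411.11506.
\bibitem{dLP2} R. F. de Lima, G. Pipoli, Isoparametric hypersurfaces in products of simply connected space forms, arXiv:2511.12527.
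\bibitem{DN} J. Dorfmeister, E. Neher, Isoparametric hypersurfaces, case $g=6$, $m=1$, Comm. Algebra 13 (1985).
\bibitem{FKM} D. Ferus, H. Karcher, H. F. M\"unzner, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, Math. Z. 177 (1981).
\bibitem{GMY} D. Gao, H. Ma, Z. Yao, On hypersurfaces of $\mathbb H^2\times\mathbb H^2$, arXiv:2209.10467; Isoparametric hypersurfaces in product spaces of space forms, arXiv:2309.15387.
\bibitem{Ho} L. Hodgkin, On the $K$-theory of Lie groups, Topology 6 (1967).
\bibitem{KKLV} F. Knop, H. Kraft, D. Luna, T. Vust, Local properties of algebraic group actions, DMV Seminar 13, Birkh\"auser, 1989.
\bibitem{Ko} A. Kollross, Hyperpolar actions on reducible symmetric spaces, arXiv:1412.2626.
\bibitem{KR} B. Kostant, S. Rallis, Orbits and representations associated with symmetric spaces, Amer. J. Math. 93 (1971).
\bibitem{LTY} H. Li, R. Tan, Z. Yao, Complete classification of isoparametric hypersurfaces in $\mathbb H^m\times\mathbb H^n$, arXiv:2609.34876.
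\bibitem{MT} M. Mimura, H. Toda, Homotopy groups of $SU(3)$, $SU(4)$ and $Sp(2)$, J. Math. Kyoto Univ. 3 (1964).
\bibitem{Mi1} R. Miyaoka, The linear isotropy group of $G_2/SO(4)$, the Hopf fibering and isoparametric hypersurfaces, Osaka J. Math. 30 (1993).
\bibitem{Mi2} R. Miyaoka, Isoparametric hypersurfaces with $(g,m)=(6,2)$, Ann. of Math. 177 (2013); Errata, ibid. 183 (2016).
\bibitem{Mu} H. F. M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren, I, Math. Ann. 251 (1980); II, ibid. 256 (1981).
\bibitem{QT} C. Qian, Z. Tang, Isoparametric foliations, a problem of Eells--Lemaire and conjectures of Leung, Proc. London Math. Soc. 112 (2016).
\bibitem{TXY} Tan, Xie, Yan, Isoparametric hypersurfaces in $S^n\times\R^m$ and $\mathbb H^n\times\R^m$, preprint, 2025.
\bibitem{Ur} F. Urbano, On hypersurfaces of $S^2\times S^2$, Comm. Anal. Geom. 27 (2019).
\bibitem{Wa} T. Wang, Isoparametric foliations of $S^n\times S^n$ of codimension $1$, arXiv:2607.21500.
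\bibitem{Wo} R. Wood, Polynomial maps from spheres to spheres, Invent. Math. 5 (1968).
\end{thebibliography}

\end{document}
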